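# Smoothness and analyticity of regular free boundaries in parabolic nonlocal obstacle problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in the obstacle problem for $\partial_t+(-\Delta)^s$, $\frac12\le s<1$, the free boundary is $C^\infty$ in space near every regular point if the obstacle is smooth, and analytic in space if the obstacle is analytic. This answers the spatial form of a question of Kukuljan. If the free boundary is bounded and all its points at a given time are regular, it is smooth, respectively analytic, in space and time near that time. The proof also covers anisotropic kernels and stationary problems with critical or subcritical drift. The main tool is that the boundary quotient of two solutions depends holomorphically on rough complex coefficients.

## 1. Introduction

Let $0<s<1$ and
$$Lu(x)=\mathrm{p.v.}\int_{\mathbb R^n}(u(x)-u(y))K(x-y)\,dy,$$
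where $K\in C^\infty(\mathbb R^n\setminus0)$ is even, positive and homogeneous of degree $-n-2s$. Write $\Lambda(\xi)\asymp|\xi|^{2s}$ for the symbol of $L$. The main example is $L=(-\Delta)^s$. We study
$$\min\{\partial_tu+Lu,\;u-\varphi\}=0\ \text{ in }\mathbb R^n\times(0,T),\qquad u(\cdot,0)=\varphi,\tag{1.1}$$
and
$$\min\{Lu+b\cdot\nabla u,\;u-\varphi\}=0\ \text{ in }\mathbb R^n,\qquad b\in\mathbb R^n.\tag{1.2}$$

### 1.1. Previous results

To my knowledge, the best known regularity of the free boundary near regular points is as follows.

| Problem | Regularity | Source |
|---|---|---|
| (1.1), $s>\frac12$ | $C^{2,\alpha}$ in the parabolic sense | Kukuljan [K2], after $C^{1,\alpha}$ in [BFR] |
| (1.1), $s=\frac12$ | $C^{1,\alpha}$ | Figalli, Ros-Oton, Serra [FRS] |
| (1.2), $s=\frac12$, $b\ne0$ | $C^{1,\alpha}$ | Fernández-Real, Ros-Oton [FR] |
| (1.2), $s>\frac12$, $b\neq0$ | $C^\infty$ for irrational $s$ | Kukuljan [K1], after $C^{1,\alpha}$ in [GPPS] |
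| (1.2), $b=0$, general $K$ | $C^\infty$ | Abatangelo, Ros-Oton [AR]; see also [BRW] |
| (1.2), $b=0$, $L=(-\Delta)^s$ | analytic | Koch, Rüland, Shi [KRS]; $C^\infty$ also in [JN] |

For (1.1), Kukuljan [K2] asks: *"Is it true that the free boundary is $C^\infty$ (at least in space) near regular points?"* His method is limited by the poor global time regularity of $u$. For $s=\frac12$ there is a further difficulty: the vanishing order of $u-\varphi$ varies along the free boundary.

### 1.2. New results

We work under the following hypothesis, modelled on $w=u-\varphi$.

**(H)** $I$ is an open interval, $w\in C^1(\mathbb R^n\times I)$ is nonnegative, and $w$ and $\nabla_{x,t}w$ are bounded. The function $f$ is Lipschitz, and in the sense of distributions
$$(\partial_t+L+b\cdot\nabla)w=f\quad\text{in }\Omega:=\{w>0\}.$$
If $s<\frac12$, then $b=0$ and $w,f$ are independent of $t$.

Let $\Gamma$ be the boundary of $\Omega$ in $\mathbb R^n\times I$, and let $\Gamma_t,\Omega_t$ be the time slices. Put $I_r=(-r^{2s},r^{2s})$ and $Q_r=B_r\times I_r$.

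We call a point of $\Gamma$ **regular** if, after translating it to the origin and rotating space, the following hold.

**(R1)** Near the origin, $\Omega=\{x_n>h(x',t)\}$ with $h\in C^1$ and $\nabla_{x'}h(0)=0$.

**(R2)** For small $r$ we have $\sup_{Q_r}w\ge cr^{1+\gamma}$ and $\sup_{Q_r}|\nabla_xw|\le Cr^\gamma$, where $c>0$ and
$$\gamma=s\ \text{ if }s\ne\tfrac12,\qquad \gamma=\frac12+\frac1\pi\arctan\frac{b_n-\partial_th(0)}{\Lambda(e_n)}\ \text{ if }s=\tfrac12.$$

A statement containing "smooth [analytic]" is asserted in both readings. In the analytic reading we always assume that $K$ is real analytic on $\mathbb R^n\setminus0$.

**Theorem 1.** *Assume (H). Suppose that the origin is a regular point and that $f$ is smooth [analytic] near it. Then, for some $\tau>0$, the map $x'\mapsto h(x',\cdot)\in C^1([-\tau,\tau])$ is smooth [analytic] near $x'=0$.*

**Theorem 2.** *Assume (H) with $s\ge\frac12$, $b=0$ and $f=f(x)$. Suppose that $\Gamma_t$ stays in a bounded set for $t$ near $t_0$, that every point of $\Gamma_{t_0}$ is regular, and that $f$ is smooth [analytic] near $\Gamma_{t_0}$. Then, for times near $t_0$, $\Gamma$ is a smooth [analytic] hypersurface of $\mathbb R^{n+1}$.*

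**Corollary 3.** *Let $\varphi$ and its derivatives up to order four be bounded and continuous. Let $u$ solve one of the following problems, in the setting of the cited papers:*

1. *(1.1) with $s>\frac12$, or with $L=\sqrt{-\Delta}$ [FRS];*
2. *(1.2) with $s=\frac12$ [FR];*
3. *(1.2) with $L=(-\Delta)^s$, $s>\frac12$ [PP, GPPS];*
4. *(1.2) with $b=0$, $0<s<1$ [CRS].*

*Take a point that is regular in the sense of those papers, and suppose $\varphi$ is smooth [analytic] near it. Then the free boundary is smooth [analytic] in space near that point. In case 1, Theorem 2 also applies.*

*Proof.* Put $w=u-\varphi$ and $f=-(L+b\cdot\nabla)\varphi$. Then $f$ is Lipschitz. It is smooth [analytic] wherever $\varphi$ is, because $L$ is convolution with a homogeneous distribution that is smooth [analytic] off the origin.

The cited papers prove that $w$ is $C^1$ and bounded with bounded gradient (on compact subintervals of $(0,T)$ in case 1). At their regular points they prove (R1) and $\sup_{Q_r}w\asymp r^{1+\gamma}$.

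Finally, $D_x^2w\ge-C$, by the comparison principle and translation invariance (see [CF], and [FR, §3]). Hence for unit vectors $e$,
$$r\,\partial_ew(x,t)\le w(x+re,t)+Cr^2\le Cr^{1+\gamma}\quad\text{in }Q_r.$$
This gives (R2). ∎

We do not prove smoothness in time at a regular point when its time slice contains non-regular points. We also do not treat (1.1) for $s<\frac12$, where the problem has a different nature [RT].

### 1.3. The method

The one-dimensional step of Lemma 5 uses an idea from Grubb [G]. A nonlocal operator with a factorization $P\sim P^-P^+$ into support-preserving factors has *local* boundary data. One removes $P^-$ and finds that $P^+v$ is concentrated on the boundary. The coefficients of $d^{s-1}$ and $d^s$, where $d$ is the distance to the boundary, then serve as Dirichlet and Neumann data, and boundary problems reduce to equations on the boundary.

The theorems of [G] assume smooth domains and even symbols, so we use this mechanism rather than those theorems. It shows that the half-space problem has one admissible boundary mode (Lemma 5). With rough coefficients the Neumann datum of a single solution need not exist. The *quotient* of the Neumann data of two solutions does exist, and it is holomorphic in the coefficients (Proposition 7). The free boundary therefore solves a compact fixed-point equation on the boundary.

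Several other ideas are borrowed:

- Obtaining higher regularity from quotients of derivatives is due to De Silva and Savin [DS]. See [Z] for analyticity in the classical problem.
- The blow-up in Lemma 6 follows the method of Serra [S].
- The cone argument is in the spirit of Rugh [R].
- Translations as parameters go back to Angenent [A] and are also used in [KRS].

## 2. The half-space problem

Write $Q_r^\pm=Q_r\cap\{\pm x_n>0\}$. Let $Z=\{x_n=0\}\subset\mathbb R^{n+1}$, with points $z=(x',t)$, and let $\tau_zv=v(z+\cdot)$.

Fix $b^0\in\mathbb R^n$, with $b^0=0$ unless $s=\frac12$, and put $\mathcal P_0=\partial_t+L+b^0\cdot\nabla$. Define $\gamma$ as in (R2), with $b^0_n$ in place of $b_n-\partial_th(0)$. Then $\gamma$ and $\gamma^*:=2s-\gamma$ lie in $(0,1)$, and
$$\Lambda(e_n)|\xi|^{2s}+ib_n^0\xi=c\,(-i\xi)^{\gamma^*}(i\xi)^{\gamma}\qquad(\xi\in\mathbb R),\quad c>0.\tag{2.1}$$
Fix exponents $\gamma<\mu<\sigma<\min\{2s,\gamma+s\}$. Set
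$$\Psi=(x_n)_+^\gamma,\qquad S_rv(x,t)=v(rx,r^{2s}t),\qquad T_r=r^{-\gamma}S_r,$$
$$|v|_\sigma^2=\int_{\mathbb R^n}\frac{|v|^2\,dx}{(1+|x|)^{n+2\sigma}},\qquad \|v\|=\operatorname*{ess\,sup}_{t\in I_1}|v(t)|_\sigma,\qquad \|v\|_*^2=\int_{I_1}|v(t)|_\sigma^2\,dt.$$
Since $\sigma<2s$, the norm $|v|_\sigma$ controls the tail $\int|v|(1+|x|)^{-n-2s}$. Also $\|\Psi\|<\infty$ and $T_r\Psi=\Psi$. A change of variables shows that $T_r$ is bounded for $\|\cdot\|$ when $r\le1$, and that
$$\|T_rv\|\le C_r\|v\|_{L^\infty_tL^2_x(Q_{1/2})}+Cr^{\sigma-\gamma}\|v\|\qquad(r\le\tfrac12).\tag{2.2}$$

Let $\mathcal A$ be the Banach space of **complex** measurable coefficients $a=(k,m,\beta)$, defined for $x,y\in\mathbb R^n$ and $t\in I_2$, with $k(x,y,t)=k(y,x,t)$ and
$$|a|=\big\||x-y|^{n+2s}k\big\|_\infty+\|m\|_\infty+\|\nabla_xm\|_\infty+\sum_{i=1}^n\big(\|\beta_i\|_\infty+\|\partial_i\beta_i\|_\infty\big)<\infty .$$
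If $s<\frac12$ we require $\beta=0$. Writing $[v]=v(x)-v(y)$, define
$$\langle L_kv,\phi\rangle=\tfrac12\iint[v][\phi]\,k\,dx\,dy,\qquad \mathcal P_a=\partial_t+(1+m)L_{K+k}+(b^0+\beta)\cdot\nabla .$$
If $|a|\le1$ and $\phi$ is supported in a fixed compact subset of a ball $B$, then for almost every $t$,
$$|\langle(\mathcal P_a-\mathcal P_0)v,\phi\rangle|\le C|a|\big(\|v\|_{H^s(B)}+|v|_\sigma\big)\|\phi\|_{H^s}.\tag{2.3}$$
Indeed, $m$ is a multiplier on $H^s$. Each $\beta_i$ is a multiplier on $H^{1/2}$ of lines parallel to $e_i$, and $\partial_i$ maps $H^{1/2}$ to $H^{-1/2}$ on such lines.

A *solution in $Q_r$* is a function $v\in L^\infty(I_r;|\cdot|_\sigma)$ that is locally in $L^2_tH^s_x$ in $Q_r$, vanishes in $Q_r^-$, and satisfies $\mathcal P_av=F\in L^\infty$ in $Q_r^+$. It is a *model solution* if $a=0$ and $F=0$. The default radius is $r=1$.

**Lemma 4.** *Let $|a|$ be small enough.*

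*(a) If $v$ is a solution and $\zeta\in C_c^\infty(Q_1)$, then $u=\zeta v$ satisfies*
$$\|u\|_{L^2H^s}+\sup_{(y,\tau)\neq0}\frac{\|u(\cdot+y,\cdot+\tau)-u\|_{L^2}}{|y|^s+|\tau|^{1/2}}\le C_\zeta(\|v\|_*+\|F\|_\infty).$$

*(b) Let $v_j$ be solutions with $\|v_j\|\le C$ and $|a_j|+\|F_j\|_\infty\to0$. Then a subsequence converges to a model solution, weak-star for $\|\cdot\|$ and strongly in $L^\infty_tL^2_x$ on compact subsets of $Q_1$.*

*Proof.* (a) Take $\zeta$ real. Let $\mathcal H$ consist of the $H^s$ functions supported in $\{x_n\ge0\}$. Since $C_c^\infty(\{x_n>0\})$ is dense in $\mathcal H$, we have $u\in L^2\mathcal H$ and $\partial_tu\in L^2\mathcal H'$. So we may test the equation with $\zeta^2\bar v$.

We use the identities
$$[v][\zeta\phi]=[u][\phi]-[\zeta]\big(v(y)[\phi]-\phi(y)[v]\big),\qquad \zeta(y)[v]=[u]-v(x)[\zeta],\tag{2.4}$$
with $\phi=(1+m)\bar u$. Young's inequality gives
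$$\big|[v][\zeta\phi]-|[u]|^2\big|\le(\tfrac14+|a|)\,|[u]|^2+C|x-y|^2\big(|v(x)|^2+|v(y)|^2\big).$$
Apply this on $B\times B$, where $\operatorname{supp}\zeta\subset Q':=B\times I'\Subset Q_1$ and $B$ is a ball. Pairs with one point outside $B$ contribute at most $C\|u\|_{L^2}\|v\|_*$.

For the drift write $\zeta\nabla v=\nabla u-v\nabla\zeta$. We have $\operatorname{Re}\langle b^0\cdot\nabla u,\bar u\rangle=0$ and $|\langle\beta\cdot\nabla u,\bar u\rangle|\le C|a|\|u\|_{H^s}^2$. For small $|a|$ we obtain
$$\|u\|_{L^\infty L^2}^2+\|u\|_{L^2H^s}^2\le C\|v\|_{L^2(Q')}\big(\|v\|_*+\|F\|_\infty\big).\tag{2.5}$$
The equation, together with (2.5) for a larger cutoff, bounds $\partial_tu$ in $L^2\mathcal H'$. Translations in space are controlled by the $H^s$ norm. Translations in time are controlled by
$$\|u(\cdot,\cdot+\tau)-u\|_{L^2}^2\le2|\tau|\,\|u\|_{L^2\mathcal H}\|\partial_tu\|_{L^2\mathcal H'}.$$

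(b) By (a), a subsequence converges weak-star, weakly in local $L^2H^s$, and strongly in $L^2_{\rm loc}(Q_1)$. By (2.3), $\mathcal P_0v_j\to0$ locally in $L^2\mathcal H'$, so the limit $v$ is a model solution. The computation giving (2.5) applies to $v_j-v$ with an additional error $o(1)$, and its right side tends to zero. ∎

**Lemma 5.** *Suppose that $S_Rv$ is a model solution with $\|S_Rv\|\le CR^\mu$ for every $R\ge1$. Then $v$ is a multiple of $\Psi$. Conversely, $\Psi$ is a model solution.*

*Proof.* *Step 1: $v=v(x_n)$.* Here we follow the reduction to the plus-factor in [G, §5].

Let $D_\pm^\theta$ be the multipliers $(\pm i\xi)^\theta$ on $\mathbb R$. They are transposes of each other. For noninteger $\theta$, $D_+^\theta$ is convolution with a multiple of $x_+^{-\theta-1}$. The operators $D_+^\theta$ form a group on distributions supported in $[0,\infty)$.

By (2.1), the equation is $Pv=0$ on $(0,\infty)$, with $P=cD_-^{\gamma^*}D_+^\gamma$. The function $D^\gamma_+\Psi$ is constant on $(0,\infty)$, so $P\Psi=0$ there. Also $\Psi\in H^s_{\rm loc}$, because $s<\gamma+\frac12$. This proves the converse assertion.

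Let $\phi\in C_c^\infty(0,\infty)$ and $\psi=D_+^{1-\gamma^*}\phi$. Then $\psi$ is smooth, vanishes near $(-\infty,0]$, and satisfies $\psi^{(l)}=O(x^{\gamma^*-2-l})$. Split it into dyadic pieces $\psi_R\in C_c^\infty(0,\infty)$, $R=1,2,4,\dots$. By scaling,
$$|P^t\psi_R|\le CR^{\gamma^*-1}(R+|x|)^{-1-2s}.$$
We may therefore sum the identities $\langle v,P^t\psi_R\rangle=0$. This gives
$$0=\langle v,P^t\psi\rangle=c\langle v,D_-^\gamma\phi'\rangle=-c\langle D_+^{1+\gamma}v,\phi\rangle .$$
So $D_+^{1+\gamma}v$ is supported at $0$, and $v$ is a finite sum $\sum_{l\ge0}c_l\Psi^{(l)}$.

Now $\Psi^{(l)}\in H^\theta_{\rm loc}$ exactly when $\theta<\gamma-l+\frac12$. Since $v\in H^s_{\rm loc}$ and $s>\gamma-\frac12$, only $l=0$ occurs. (The term $l=1$ corresponds to Grubb's Dirichlet datum.)

*Step 2: the general case.* Suppose $\|S_Rv\|_*\le CR^\theta$ for $R\ge1$, with $\theta<\sigma$. Fix $z\in Z$ and put $v'=\tau_zv-v$. Lemma 4(a), applied to $S_{2R}v$, gives $\|S_Rv'\|_{L^2(Q_1)}\le C_zR^{\theta-s}$. Summing over dyadic annuli,
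$$\|S_Rv'\|_*^2\le C_z\sum_{i\ge0}2^{-i(n+2\sigma)}2^{i(n+2s)}(2^iR)^{2\theta-2s}\le C_zR^{2\theta-2s}.$$
Thus every $l$-fold tangential difference of $v$ has growth exponent at most $\mu-ls$. It vanishes once $\mu-ls<-(n+2s)/2$.

If $v\neq0$, let $l\ge0$ be maximal such that some $l$-fold difference is nonzero. That difference depends only on $x_n$, so by Step 1 it is a nonzero multiple of $\Psi$. Hence $\gamma\le\mu-ls$. Since $\mu<\gamma+s$, we get $l=0$. ∎

Fix a real $\phi_0\in C_c^\infty(Q^+_{1/2})$ with $\iint\Psi\phi_0=1$. Put
$$\ell(v)=\iint v\phi_0,\qquad N(v)=\|v-\ell(v)\Psi\|.$$
Since $T_r\Psi=\Psi$,
$$|\ell(T_rv)-\ell(v)|\le C_rN(v)\qquad(r\le1).\tag{2.6}$$

**Lemma 6.** *There is $\rho\in(0,\frac18]$ with $\rho^{2s-\gamma}\le\frac1{16}$ and the following property. For each $\varepsilon>0$ there is $\delta>0$ such that every solution with $|a|\le\delta$ satisfies*
$$N(T_\rho v)\le\tfrac18N(v)+\varepsilon|\ell(v)|+\delta^{-1}\|F\|_\infty .$$

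*Proof.* We first show that model solutions satisfy
$$N(T_rv)\le C_1r^{\mu-\gamma}N(v)\qquad\text{for dyadic }r\le1.\tag{2.7}$$
Otherwise there are model solutions $v_j$ with $N(v_j)=1$ and dyadic $r_j$ with $r_j^{\gamma-\mu}N(T_{r_j}v_j)\to\infty$. We may assume that $r_j$ maximizes this expression among dyadic $r\in[r_j,1]$. Necessarily $r_j\to0$. Set
$$u_j=\frac{T_{r_j}v_j-\ell(T_{r_j}v_j)\Psi}{N(T_{r_j}v_j)}.$$
Then $\|u_j\|=1$, $\ell(u_j)=0$, and $N(T_Ru_j)\le R^{\mu-\gamma}$ for dyadic $R\in[1,1/r_j]$. Summing (2.6) with $r=\frac12$ over these scales gives $\|S_Ru_j\|\le CR^\mu$.

By Lemmas 4(b) and 5, a subsequence converges locally in $L^\infty_tL^2_x$ to a multiple of $\Psi$. The limit is zero because $\ell(u_j)=0$. The region $|x|>R$ contributes at most $CR^{-\sigma}\|S_Ru_j\|\le CR^{\mu-\sigma}$ to $\|u_j\|$. Hence $\|u_j\|\to0$, a contradiction. This proves (2.7).

Now fix a small dyadic $\rho$, and suppose that the lemma fails for some $\varepsilon$. Then there are solutions with $\|v_j\|=1$, $|a_j|\le1/j$ and
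$$N(T_\rho v_j)>\tfrac18N(v_j)+\varepsilon|\ell(v_j)|+j\|F_j\|_\infty .$$
The left side is bounded, so $F_j\to0$. Pass to a subsequence such that $v_j\to v$ as in Lemma 4(b) and $N(v_j)\to N_\infty$. Then $N(v)\le N_\infty$ and $\limsup\|v_j-v\|\le2N_\infty$. By (2.7) and (2.2),
$$\limsup N(T_\rho v_j)\le(C_1\rho^{\mu-\gamma}+C\rho^{\sigma-\gamma})N_\infty\le\tfrac1{16}N_\infty,$$
provided $\rho$ was chosen small, independently of $\varepsilon$. Thus $N_\infty=0$ and $\ell(v_j)\to0$, contradicting $\|v_j\|=1$. ∎

## 3. The boundary quotient is holomorphic

Let $T=T_\rho$, and let $C_0$ be the constant in (2.6) for $r=\rho$. Put $\kappa=1/(8C_0)$ and $\varepsilon=\kappa/8$, and fix $\delta$ by Lemma 6. For $z\in Z$ define
$$A_j[v](z)=\ell(T^j\tau_zv).$$
This is the coefficient of $\Psi$ in $v$ at the point $z$ and scale $\rho^j$.

**Proposition 7.** *Let $p$ range over a neighbourhood of $p^0$ in a complex Banach space. Let $U_p,V_p$ be solutions in $Q_2$ with the same coefficients $a_p$, where $|a_p|\le\delta$. Assume that:*

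- *$U_p,V_p$ are holomorphic in $p$ with values in $L^\infty(I_2;|\cdot|_\sigma)$, and their right sides are continuous in $p$ with values in $L^\infty$;*
- *$U_{p^0}$ is bounded and continuous, and $\liminf_{r\to0}\|T_rU_{p^0}\|>0$.*

*Then there are $\alpha\in(0,1)$ and a closed ball $\Sigma\subset Z\cap Q_1$ centred at $0$ such that*
$$q_p(z)=\lim_{j\to\infty}\frac{A_j[V_p](z)}{A_j[U_p](z)}$$
*exists uniformly for $z\in\Sigma$ and $p$ near $p^0$. The map $p\mapsto q_p\in C^\alpha(\Sigma)$ is holomorphic. For large $j$, uniformly in $z$ and $p$,*
$$c2^{-j}\le|A_j[U_p]|\le C2^j,\qquad \|T^j\tau_zU_p\|+\|T^j\tau_zV_p\|\le C|A_j[U_p](z)|.\tag{3.1}$$

*Proof.* Consider $z$ with $z+Q_1\subset Q_2$. Translation and rescaling by $r\le1$ preserve $\mathcal P_0$ and do not increase $|a|$. Here we use that $\beta$ acquires the factor $r^{2s-1}$, and that $\beta=0$ when $s<\frac12$.

If $v$ has right side $F$, then $T^j\tau_zv$ has right side bounded by $16^{-j}\|F\|_\infty$. Define the seminorm
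$$E_j[v]=N(T^j\tau_zv)+16^{1-j}\delta^{-1}\|F\|_\infty .$$
Lemma 6 and (2.6) give
$$|A_{j+1}-A_j|\le C_0E_j,\qquad E_{j+1}\le\tfrac18E_j+\tfrac\kappa8|A_j|.\tag{3.2}$$

*An invariant cone.* If $E_j<\kappa|A_j|$, then (3.2) gives
$$\tfrac78|A_j|\le|A_{j+1}|\le\tfrac98|A_j|,\qquad E_{j+1}<\kappa|A_{j+1}|.$$
If instead $E_j\ge\kappa|A_j|$ for all $j$, then $E_{j+1}\le E_j/4$, and so $\|T^j\tau_zv\|\to0$.

The second alternative is excluded for $v=U_{p^0}$ and $z=0$. So $E_{j_0}<\kappa|A_{j_0}|$ there for some $j_0$. This strict inequality persists for $(p,z)$ near $(p^0,0)$, by the continuity assumptions. It then holds for all $j\ge j_0$, which proves (3.1) for $U$.

*Convergence.* Fix $(p,z)$. For $j\ge j_0$ put
$$q_j=\frac{A_j[V]}{A_j[U]},\qquad W_j=V-q_jU,\qquad e_j=\frac{E_j[W_j]}{|A_j[U]|}.$$
The function $W_j$ is a solution with $A_j[W_j]=0$. By (3.2),
$$|q_{j+1}-q_j|=\frac{|A_{j+1}[W_j]|}{|A_{j+1}[U]|}\le2C_0e_j,$$
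$$e_{j+1}\le\frac{E_{j+1}[W_j]}{|A_{j+1}[U]|}+\kappa|q_{j+1}-q_j|\le\tfrac14e_j+\tfrac14e_j .$$
Hence $e_j+|q_{j+1}-q_j|\le C2^{-j}$ uniformly. Writing $V=W_j+q_jU$ gives (3.1) for $V$.

*Holomorphy.* Differentiating the test function gives $|\nabla_zA_j[v]|\le C\rho^{-2j}\|T^j\tau_zv\|$. So each $q_j$ is holomorphic in $p$ with values in $C^1(\Sigma)$, and $\|q_j\|_{C^1}\le C\rho^{-2j}$ by (3.1). By interpolation,
$$\|q_{j+1}-q_j\|_{C^\alpha}\le C\big(2^{\alpha-1}\rho^{-2\alpha}\big)^j.$$
This is summable for small $\alpha$. A uniform limit of holomorphic maps is holomorphic. ∎

## 4. From the quotient to the free boundary

Assume (H). Below, $\partial_e$ runs over $\partial_1,\dots,\partial_n,\partial_t$.

**Lemma 8.** *(a) For $\zeta\in C_c^\infty(\mathbb R^n\times I)$ we have $\zeta\partial_ew\in L^2_tH^s_x$, with a bound that is uniform under spatial translations of $\zeta$.*

*(b) If the origin is regular, then $\sup_{t\in I_r}\int_{B_r}|\partial_nw|\,dx\ge cr^{n+\gamma}$ for small $r$.*

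*Proof.* (a) The function $v=\pm\partial_ew$ is bounded and continuous. It vanishes outside $\Omega$, and in $\Omega$ it solves the equation with bounded right side $\pm\partial_ef$.

Let $v_\epsilon$ be a mollification and put $u=(v_\epsilon-\theta)_+$, where $\theta>0$. For small $\epsilon$, the mollified equation holds classically on the support of $\zeta u$. Multiply it by $\zeta^2u$, integrate the first-order terms by parts, and use
$$[v_\epsilon][\zeta^2u]\ge[u][\zeta^2u]=[\zeta u]^2-u(x)u(y)[\zeta]^2 .$$
This bounds $\|\zeta u\|_{L^2H^s}$ independently of $\epsilon$ and $\theta$. Let $\epsilon\to0$ and then $\theta\to0$.

(b) By (R2), at some time in $I_r$ we have $w\ge cr^{1+\gamma}$ on a ball of radius $cr$ inside $B_{2r}$. At that time $|h|\le Cr$ for $|x'|\le2r$. Integrate $\partial_nw$ along vertical segments from the free boundary to this ball, and then replace $r$ by a fixed multiple of it. ∎

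**Change of variables.** Let $G(x,t)$ be $C^1$ and uniformly bi-Lipschitz in $x$. Put
$$J=\det D_xG,\qquad \mathbf b=(D_xG)^{-1}(b-\partial_tG),\qquad K_G=K\big(G(x,t)-G(y,t)\big)J(x,t)J(y,t).$$
Suppose that $J>0$ is Lipschitz in $x$, and that each $\mathbf b_i$ is bounded and Lipschitz in $x_i$. Then $v=(\partial_ew)\circ G$, meaning $(\partial_ew)(G(x,t),t)$, satisfies
$$\partial_tv+J^{-1}L_{K_G}v+\mathbf b\cdot\nabla v=(\partial_ef)\circ G\tag{4.1}$$
on the preimage of $\Omega$. For mollifications of $\partial_ew$ this follows from the chain rule and a change of variables in the bilinear form. Lemma 8(a) allows passage to the limit.

The next lemma says that the vector of boundary quotients is normal to $\Gamma$.

**Lemma 9.** *Let $\mathbf G$ be a $C^1$ map into space-time such that $W=w\circ\mathbf G$ vanishes in $Q_2^-$. Put $\mathbf v=(\nabla_{x,t}w)\circ\mathbf G$. Suppose that, for one parameter value, each component of $\mathbf v$ is a function $V_p$ as in Proposition 7, with $U_p=(\partial_nw)\circ\mathbf G$. Let $\mathbf q$ be the vector of quotients. Then $\mathbf q\cdot\partial_{z_i}\mathbf G=0$ on $\Sigma$ for every coordinate $z_i$ of $Z$.*

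*Proof.* We have $\partial_{z_i}W=\mathbf v\cdot\partial_{z_i}\mathbf G$. By (3.1) and the continuity of $D\mathbf G$,
$$\partial_{z_i}A_j[W]=A_j[\partial_{z_i}W]=A_j[U_p]\big(\mathbf q\cdot\partial_{z_i}\mathbf G+o(1)\big)$$
uniformly on $\Sigma$. On the other hand, $W=\int_0^{x_n}\partial_nW$, so
$$|A_j[W]|\le C\rho^j\|T^j\tau_z\mathbf v\|\le C(2\rho)^j\le C4^{-j}.$$
The real continuous function $A_j[U_p]$ has one sign on $\Sigma$ and modulus at least $c2^{-j}$. If $\mathbf q\cdot\partial_{z_i}\mathbf G$ were nonzero at an interior point, integration along a short segment in the direction $z_i$ would give $c2^{-j}\le C4^{-j}$ for all large $j$. This is impossible. ∎

The following lemma lets us use a compact fixed-point equation without knowing that its linearization is invertible.

**Lemma 10.** *Let $Y\hookrightarrow Y_0$ be real Banach spaces. Let $\mathcal F:\mathbb R^l\times Y\to Y$ and $\mathcal G:\mathbb R^l\times Y\to Y_0^l$ be smooth [analytic] near $(0,0)$, with $D_g\mathcal F(0,0)$ compact. Suppose that $\lambda\mapsto g_\lambda$ is continuous into $Y$ and $C^1$ into $Y_0$, and that*
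$$g_0=0,\qquad g_\lambda=\mathcal F(\lambda,g_\lambda),\qquad\nabla_\lambda g_\lambda=\mathcal G(\lambda,g_\lambda).$$
*Then $\lambda\mapsto g_\lambda\in Y$ is smooth [analytic] near $0$.*

*Proof.* The operator $\mathcal B=1-D_g\mathcal F(0,0)$ is Fredholm. By Hahn–Banach there is a bounded linear map $\pi:Y_0\to\mathbb R^k$ that is injective on $\ker\mathcal B$. Then $(\mathcal B,\pi):Y\to Y\times\mathbb R^k$ is injective and Fredholm, so it has a bounded left inverse $\mathcal L$.

By the implicit function theorem, the equation
$$\mathcal L\big(g-\mathcal F(\lambda,g),\ \pi g-\xi\big)=0$$
has a locally unique solution $g=\Phi(\lambda,\xi)$, and $\Phi$ is smooth [analytic]. By continuity, $g_\lambda=\Phi(\lambda,\pi g_\lambda)$.

The function $y(\tau)=\pi g_{\tau\lambda}$ solves the finite-dimensional problem
$$y'=\lambda\cdot\pi\mathcal G\big(\tau\lambda,\Phi(\tau\lambda,y)\big),\qquad y(0)=0.$$
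Hence $y(1)=\pi g_\lambda$ is smooth [analytic] in $\lambda$, and so is $g_\lambda$. ∎

We also use **Lions' theorem** [LM, Ch. 3]. Let $\mathcal V\subset H\subset\mathcal V'$ be a Hilbert triple and $I$ a bounded interval. Suppose that $\mathcal M(t):\mathcal V\to\mathcal V'$ is weakly measurable and uniformly bounded, and that
$$\operatorname{Re}\langle\mathcal M(t)\psi,\bar\psi\rangle\ge c\|\psi\|_{\mathcal V}^2-C\|\psi\|_H^2.$$
Then $\partial_t+\mathcal M$ is an isomorphism from
$$\mathcal W=\{\psi\in L^2(I;\mathcal V):\ \partial_t\psi\in L^2(I;\mathcal V'),\ \psi(\inf I)=0\}\hookrightarrow C(\bar I;H)$$
onto $L^2(I;\mathcal V')$.

## 5. Proof of Theorem 1

We may assume $n\ge2$. First let $s\ge\frac12$.

**Step 1: normalization.** Replace $w$ by $w(x+t\,\partial_th(0)e_n,t)$. This replaces $b_n$ by $b_n-\partial_th(0)$, preserves (R2), and gives $\nabla_{x',t}h(0)=0$. Set $b^0=b$ if $s=\frac12$, and $b^0=0$ otherwise.

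Now rescale by $S_r$ with $r$ small. We may then assume that $\Omega=\{x_n>h\}$ in $Q_4$ and that $f$ is smooth [analytic] near $\overline{Q_4}$. After cutting off $h$ outside $Q_4$, we may also assume that $\|h\|_{C^1(Z)}+|b-b^0|$ is as small as we wish.

Choose $\chi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$. Put
$$G^0(x,t)=(x',\,x_n+\chi(x_n)h(x',t)),\qquad v_e^0=(\partial_ew)\circ G^0 .$$
By (4.1), the $v^0_e$ are solutions in $Q_2$ with common coefficients $a^0$ and right sides $F_e^0=(\partial_ef)\circ G^0$. The formulas in Step 3, with $\lambda=0$ and $g=0$, show that $|a^0|$ is as small as we wish. Lemma 8(b) gives $\liminf_{r\to0}\|T_rv_n^0\|>0$.

**Step 2: a holomorphic family.** Let $\mathcal V$ consist of the $H^s$ functions supported in $\overline{B_2}\cap\{x_n\ge0\}$, and take the time interval $I_2$. By Lions' theorem, $\mathcal P_0:\mathcal W\to L^2\mathcal V'$ is invertible. By (2.3), so is $\mathcal P_a$ for small $|a|$, and its inverse is holomorphic in $a$.

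For $p=(a,(F_e)_e)\in\mathcal A\times L^\infty(Q_2)^{n+1}$ near $p^0=(a^0,(F^0_e)_e)$, define
$$v_e(p)=v_e^0+\mathcal P_a^{-1}\big(F_e-F_e^0-(\mathcal P_a-\mathcal P_{a^0})v_e^0\big).\tag{5.1}$$
This is the unique element of $v_e^0+\mathcal W$ satisfying $\mathcal P_av=F_e$ in $Q_2^+$. In particular, the exterior and initial values do not depend on $p$.

Apply Proposition 7 with $U=v_n$ and $V=v_e$ for each $e$. We obtain a ball $\Sigma$ and a holomorphic map
$$p\mapsto\mathbf q'(p)=(q_1,\dots,q_{n-1},q_t)\in C^\alpha(\Sigma)^n .$$
It is real for real $p$.

**Step 3: deformations.** Let $Y$ be the space of real $g\in C^1(Z)$ supported in $\Sigma$, and let $Y_0=C(\Sigma)$. Choose $\eta\in C_c^\infty(\operatorname{int}\Sigma)$ equal to $1$ near $0$. Choose $\tilde\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$.

For small $(\lambda,g)\in\mathbb R^{n-1}\times Y$, put $H=h+g$ and
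$$G_{\lambda,g}(x,t)=\big(x'+\tilde\chi(x_n)\eta(x',t)\lambda,\ \ x_n+\chi(x_n)H(x',t)\big).$$
Since $\chi=\chi'=0$ wherever $\tilde\chi'\ne0$, direct calculation gives
$$J=(1+\tilde\chi\,\lambda\cdot\nabla_{x'}\eta)(1+\chi'H),$$
$$\mathbf b'=(1+\tilde\chi\,\lambda\otimes\nabla_{x'}\eta)^{-1}\big(b'-(\tilde\chi\,\partial_t\eta+\tilde\chi'\eta\,b_n)\lambda\big),$$
$$\mathbf b_n=\frac{b_n-\chi\,\partial_tH-\chi\,\mathbf b'\cdot\nabla_{x'}H}{1+\chi'H}.$$
Thus $J$ is Lipschitz, $\mathbf b'$ is smooth, and $\mathbf b_n$ is smooth in $x_n$. So (4.1) has data
$$p(\lambda,g)=\Big(\big(K_G-K,\ J^{-1}-1,\ \mathbf b-b^0\big),\ \big((\partial_ef)\circ G\big)_e\Big),\qquad G=G_{\lambda,g},$$
and $p(0,0)=p^0$.

The map $(\lambda,g)\mapsto p(\lambda,g)$ is smooth [analytic]. For $J$ and $\mathbf b$ this is clear from the formulas. For the kernel, write
$$|x-y|^{n+2s}K(G(x)-G(y))=K\Big(\frac{G(x)-G(y)}{|x-y|}\Big).$$
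The argument on the right is a continuous affine function of $(\lambda,g)$ with values in $L^\infty$. Its values lie in a fixed compact subset of $\mathbb R^n\setminus0$. Composition with a smooth [analytic] function is a smooth [analytic] operation on $L^\infty$, by Taylor's formula. The same reasoning applies to $(\partial_ef)\circ G$.

**Step 4: the equation on the boundary.** Put
$$\vartheta_\lambda(x',t)=(x'+\eta(x',t)\lambda,\,t),\qquad g_\lambda=h\circ\vartheta_\lambda-h .$$
Then $g_\lambda$ is continuous into $Y$ and $C^1$ into $Y_0$. The chain rule gives
$$\partial_{\lambda_i}g_\lambda=\eta\,\big[(D\vartheta_\lambda)^{-T}\nabla_z(h+g_\lambda)\big]_i,\qquad i<n.\tag{5.2}$$
The right side is an analytic function of $(\lambda,g_\lambda)\in\mathbb R^{n-1}\times Y$ with values in $Y_0$.

The preimage of $\Omega$ under $G_{\lambda,g_\lambda}$ is $\{x_n>0\}$ within $Q_3$. This map equals $G^0$ outside the compact set $\{z\in\Sigma,\ |x_n|\le1\}\subset Q_2$. Hence $(\partial_ew)\circ G_{\lambda,g_\lambda}-v_e^0$ belongs to $L^2\mathcal V$ and vanishes near the initial time. By (4.1) it belongs to $\mathcal W$. Uniqueness in Step 2 gives
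$$(\partial_ew)\circ G_{\lambda,g_\lambda}=v_e\big(p(\lambda,g_\lambda)\big).$$
Lemma 9, with $\mathbf G=(G_{\lambda,g_\lambda},t)$, now yields on $\Sigma$
$$\nabla_z(h+g_\lambda)=\mathcal N(\lambda,g_\lambda),\qquad \mathcal N(\lambda,g):=-(D\vartheta_\lambda)^T\mathbf q'\big(p(\lambda,g)\big).\tag{5.3}$$
The map $\mathcal N$ is smooth [analytic] from $\mathbb R^{n-1}\times Y$ into $C^\alpha(\Sigma)^n$, although elements of $Y$ are only $C^1$. This gain provides the compactness we need.

**Step 5: conclusion.** Choose $\eta_1\in C_c^\infty(\operatorname{int}\Sigma)$ equal to $1$ on $\operatorname{supp}\eta$. Set
$$\mathcal F(\lambda,g)=\eta_1(1-\Delta_z)^{-1}\Big(g-\operatorname{div}_z\big[\eta_1\big(\mathcal N(\lambda,g)-\mathcal N(0,0)\big)\big]\Big).\tag{5.4}$$
By Schauder estimates, $\mathcal F$ is smooth [analytic] into the $C^{1,\alpha}$ functions supported in $\Sigma$. This space embeds compactly in $Y$, so $D_g\mathcal F(0,0)$ is compact.

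By (5.3), the expression in square brackets equals $\nabla_zg_\lambda$ when $g=g_\lambda$. Hence $\mathcal F(\lambda,g_\lambda)=g_\lambda$. Together with (5.2), Lemma 10 shows that $\lambda\mapsto g_\lambda\in Y$ is smooth [analytic]. For small $|t|$,
$$h(\lambda,t)=h(0,t)+g_\lambda(0,t).$$
This proves the theorem for $s\ge\frac12$.

If $s<\frac12$, take $h$, $g$, $\eta$, $\eta_1$ and the data $p$ independent of $t$. Then $\mathbf b=0$. In Step 2, replace Lions' theorem by the Lax–Milgram isomorphism $\mathcal V\to\mathcal V'$. Sections 2–4 apply to time-independent functions, and Steps 3–5 are unchanged with $z=x'$. ∎

## 6. Proof of Theorem 2

A reparametrization of time must be the same at all points of space, because $L$ is nonlocal. We therefore repeat the argument with a global linear problem.

**Step 1: geometry.** Let $t_0=0$. By Theorem 1, $M=\Gamma_0$ is a compact smooth [analytic] hypersurface, or a finite set if $n=1$. It bounds $O=\Omega_0$. Let $\nu$ be its unit normal pointing into $O$.

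Use coordinates $x=y+d\,\nu(y)$, $y\in M$, in a thin tube near which $f$ is smooth [analytic]. Shrink $I$ to a short, relatively compact interval around $0$. By (R1) and compactness, $\Gamma=\{d=h(y,t)\}$ with $h\in C^1(M\times\bar I)$ and $h(\cdot,0)=0$.

Let $\chi(d)$ be a cutoff supported in the tube and equal to $1$ near $0$. For $H=h+g$ put
$$G_g(x,t)=x+\chi(d)H(y,t)\nu(y),\qquad\vartheta_\lambda(t)=t+\lambda\eta(t).$$
Here $\eta\in C_c^\infty(I)$ equals $1$ near $0$; its support is chosen in Step 3. As in (4.1), the function $v=(\partial_ew)(G_g(x,t),\vartheta_\lambda(t))$ solves
$$\partial_tv+(1+m)L_{K+k}v+\beta\,\partial_dv=F_e\tag{6.1}$$
on the preimage of $\Omega$, where
$$k=K_{G_g}-K,\qquad 1+m=\frac{\vartheta_\lambda'}{J},\qquad\beta=-\frac{\chi\,\partial_tH}{1+\chi'H},\qquad F_e=\vartheta'_\lambda\,(\partial_ef)\circ G_g .$$
In the tube,
$$J=(1+\chi'H)\,\frac{\det(1+(d+\chi H)D\nu)}{\det(1+d\,D\nu)},$$
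and $J=1$ outside it.

Regard $p=(k,m,\beta,(F_e)_e)$ as complex data. We norm $k$ and $m$ as in $\mathcal A$, and $F_e$ in $L^\infty$. We require $\beta$ to be supported in $\{d\in\operatorname{supp}\chi\}$, with norm $\|\beta\|_\infty+\|\partial_d\beta\|_\infty$.

As in Section 5, $p(\lambda,g)$ is smooth [analytic] in $(\lambda,g)\in\mathbb R\times C^1$. For $p^0=p(0,0)$ the coefficient $\beta^0$ is real, and $k^0,m^0$ are small if $I$ is short.

**Step 2: the global linear problem.** Choose $\sigma'>0$ smaller than all the exponents $\gamma$ occurring on $M$. Put $\varpi=\langle x\rangle^{-n/2-\sigma'}$ and
$$\mathcal V=\{\psi:\ \varpi\psi\in H^s,\ \operatorname{supp}\psi\subset\overline O\},$$
with pivot space $L^2(O,\varpi^2dx)$. For $u=\varpi\psi$ we claim that
$$|\langle L_{K+k}\psi,\varpi\phi\rangle-\langle L_{K+k}u,\phi\rangle|\le C\big(\|u\|_{L^2}\|\phi\|_{H^s}+\|u\|_{H^s}\|\phi\|_{L^2}\big).$$
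For $|x-y|\le1$ this follows from (2.4) with $\zeta=\varpi$, since $|\nabla\varpi|\le C\varpi$. For $|x-y|>1$ the difference is controlled by the kernel
$$\Big(1+\frac{\varpi(x)}{\varpi(y)}\Big)|x-y|^{-n-2s}\le C\langle x-y\rangle^{-n-2s}+C\varpi(x)\langle y\rangle^{-n/2+\sigma'-2s}.$$
This kernel is bounded on $L^2$, because $0<\sigma'<2s$. The claim follows.

The drift form is bounded on $\mathcal V$, by the argument for (2.3) applied on normal lines. For the real coefficient $\beta^0$, integration by parts in $d$ bounds its real part by $C\|u\|_{L^2}^2$.

Lions' theorem therefore applies at $p^0$, and a Neumann series gives a holomorphic inverse near $p^0$. The pulled-back derivatives of $w$ lie in $L^2(I;\mathcal V)$: sum the bounds of Lemma 8(a) over unit balls with weight $\varpi^2$. So formula (5.1) defines holomorphic families $v_e(p)$ solving (6.1) in $O\times I$.

**Step 3: boundary quotients.** Fix $y_0\in M$ and rotate so that $\nu(y_0)=e_n$. Let $y(x')$ be the graph parametrization of $M$ at $y_0$. Extend the germ of $x\mapsto y(x')+x_n\nu(y(x'))$ to a smooth diffeomorphism of $\mathbb R^n$. We may take it arbitrarily $C^1$-close to a translation, and equal to that translation outside a ball.

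Pull (6.1) back by this map and rescale by $S_r$. Set $b^0=-\partial_th(y_0,0)e_n$ if $s=\frac12$, and $b^0=0$ otherwise. At $p=p^0$ the rescaled drift tends to $b^0$ uniformly on $Q_3$ as $r\to0$, and its $x_n$-derivative tends to zero. We cut off its difference from $b^0$ outside $B_2$.

The kernel and the multiplier are close to $K$ and $1$ in the norms of $\mathcal A$, because $G_0(\cdot,t)\to\mathrm{id}$ in $C^1$ as $t\to0$. Thus $|a_p|\le\delta$ for a fixed small $r$ and all $p$ near $p^0$.

Since $\sigma'<\sigma$, Lemma 8(b) and Proposition 7 apply. They give a holomorphic quotient vector $\mathbf q(p)=(\mathbf q_x,q_t)$, with values in $C^\alpha$ of a neighbourhood of $(y_0,0)$ in $M\times I$. We have $\mathbf q_x\cdot\nu(y_0)=1$, so $\mathbf q_x\cdot\nu(y)\ne0$ after shrinking the neighbourhoods.

The interiors of finitely many such neighbourhoods cover $M\times I'$, for some closed interval $I'$ with $0$ in its interior. Take $\eta$ supported in the interior of $I'$. Let $Y$ be the space of real $g\in C^1(M\times\mathbb R)$ supported in $M\times I'$, and let $Y_0=C(M\times I')$.

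**Step 4: conclusion.** Put $g_\lambda(y,t)=h(y,\vartheta_\lambda(t))-h(y,t)$. For $g=g_\lambda$ the preimage of $\Omega$ is $O\times I$, and nothing is changed near the initial time. By uniqueness, the pulled-back derivatives of $w$ equal $v_e(p(\lambda,g_\lambda))$.

In each chart, Lemma 9 gives an identity of one-forms on $M\times I'$. With $H=h+g_\lambda$ it reads
$$\mathrm dH=-\frac{\mathbf q_x\cdot(\mathrm dy+H\,\mathrm d\nu)+q_t\,\vartheta_\lambda'\,\mathrm dt}{\mathbf q_x\cdot\nu}.$$
A partition of unity turns this into $\nabla(h+g_\lambda)=\mathcal N(\lambda,g_\lambda)$, where $\mathcal N$ is smooth [analytic] from $\mathbb R\times Y$ into $C^\alpha$. Also
$$\partial_\lambda g_\lambda=\eta\,\partial_t(h+g_\lambda)/\vartheta'_\lambda .$$

Define $\mathcal F$ by (5.4), using the Laplacian of $M\times\mathbb R$ and a cutoff $\eta_1(t)$. Lemma 10 shows that $\lambda\mapsto g_\lambda\in Y$ is smooth [analytic]. Near $t=0$ we have $g_\lambda(y,t)=h(y,t+\lambda)-h(y,t)$. Hence, uniformly there,
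$$|\partial_t^lh|\le C_l\qquad[\,|\partial_t^lh|\le C^{l+1}l!\,]\qquad\text{for all }l.$$

Theorem 1 and the implicit function theorem give the same bounds for the spatial derivatives of $h$ in graph coordinates on $M$, uniformly in $t$. Bounds on all pure derivatives imply joint smoothness, by localization and the Fourier transform. Uniform bounds $C^{l+1}l!$ on the derivatives in each group of variables imply joint analyticity [B]. Therefore $h$, and with it $\Gamma$, is smooth [analytic]. ∎
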